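# De Giorgi-type rigidity up to the critical dimension for nonlocal phase transitions with general radial kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider nonlocal Allen–Cahn equations whose kernel is radial and has finite first moment at infinity. The kernel may be integrable or singular, and no scale invariance or extension property is assumed. We prove that minimizers are one-dimensional for $n\le7$, and that monotone solutions connecting the two phases are one-dimensional for $n\le8$. Both dimensions are optimal in this class.

## 1. Introduction

Let $n\ge2$, $\delta_zv(x)=v(x+z)-v(x)$ and $\omega(z)=\min(|z|,|z|^2)$. We study
$$Lu=W'(u)\quad\text{in }\mathbb R^n,\qquad Lv=\tfrac12\int(\delta_zv+\delta_{-z}v)K(z)\,dz,\tag{1}$$
under the following hypotheses.

- **(H1)** $K:\mathbb R^n\to[0,\infty]$ is radial and lower semicontinuous, $K(0)>0$, and $\int\omega K<\infty$.
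- **(H2)** $W\in C^\infty([-1,1])$, $W>0$ on $(-1,1)$, $W(\pm1)=W'(\pm1)=0$, and $W''(\pm1)>0$.
- **(H3)** $\int K>\max_{[-1,1]}(-W'')$.

Condition (H3) is automatic if $K\notin L^1$. It excludes the weak-coupling regime, where discontinuous solutions with arbitrary interfaces exist [BC].

A *solution* is a measurable $u:\mathbb R^n\to[-1,1]$ satisfying (1) in distributions. Solutions are smooth (Lemma 2). The energy is
$$E(v,\Omega)=\frac14\iint_{\{x\in\Omega\text{ or }x+z\in\Omega\}}(\delta_zv(x))^2K(z)\,dx\,dz+\int_\Omega W(v).$$
A solution $u$ is a *minimizer* if $E(u,B)\le E(v,B)$ for all balls $B$ and all Lipschitz $v:\mathbb R^n\to[-1,1]$ equal to $u$ outside $B$. This includes minimizers among all measurable competitors. We call $u$ *one-dimensional* if it depends only on $x\cdot\nu$ for some unit vector $\nu$.

**Theorem 1.** *Assume (H1)–(H3).*

*(a) If $n\le7$, every minimizer is one-dimensional.*

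*(b) If $n\le8$, every solution with $\partial_nu\ge0$ and $u(x',x_n)\to\pm1$ pointwise as $x_n\to\pm\infty$ is one-dimensional.*

*(c) In any dimension, a minimizer is one-dimensional if $u(R_jx)\to\operatorname{sign}(x\cdot\nu)$ in $L^1_{\rm loc}$ for some unit vector $\nu$ and some $R_j\to\infty$.*

*(d) Let $n\le3$. Suppose $W'$ has a single zero in $(-1,1)$, at which $W''<0$. Suppose also that $K$ is radially nonincreasing or has finite second moment. Then every solution with $\partial_nu>0$ is one-dimensional.*

*(e) For some pair $(K,W)$ satisfying (H1)–(H3), statement (a) fails for $n\ge8$ and (b) fails for $n\ge9$.*

The theorem applies to the following equations and operators.

- The Kac–Ising equation $m=\tanh(\beta J*m)$, where $\beta>1$ and $J$ is a probability density satisfying (H1). Take $u=m/m_\beta$, where $m_\beta=\tanh(\beta m_\beta)>0$.
- Truncated and tempered fractional Laplacians, and $(1-\Delta)^s-1$, for every $s\in(0,1)$.
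- Finite sums of fractional Laplacians with exponents in $(\frac12,1)$.
- The finite-depth water-wave operators, for which De Giorgi's question is posed as a conjecture in [DMV, §3.3]. See Section 8.

### Previous results

For the Laplacian, De Giorgi's conjecture was proved for $n=2,3$ in [GG, AC]. Savin [S1] proved the analogues of (a)–(c), and [DKW, LWW] showed that his dimensions are optimal. Recent preprints remove the limit assumption for $n=4$ [C+, L+] and for $n\le8$ [O].

For the fractional Laplacian, Savin [S2] proved (a)–(c) when $s\in[\frac12,1)$. Dipierro, Serra and Valdinoci [DSV] proved (c) for $s<\frac12$, and (a), (b) for $s$ close to $\frac12$. Figalli and Serra [FS] removed the limit assumption for $s=\frac12$, $n=4$.

For general classes of kernels without scale invariance, symmetry was known in the plane [HV, HRSV, FaS]. Dimension three was reached for particular operators with a local extension, such as sums of fractional Laplacians [CS] and water-wave operators [CMV]. For the related sharp-interface problem with truncated kernels, flatness is known for $n\le3$ [CSV].

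**What is new.** To my knowledge, Theorem 1 is the first such result for general kernels in any dimension $n\ge4$, and it reaches the critical dimensions. Savin remarks in [S2] that the extension is not essential to his method. His proof does use power-law asymptotics of the profile, a Harnack inequality and Schauder estimates. We need none of these for $L$. As in [S1, S2], the limit assumption in (b) is retained for $4\le n\le8$.

### Method

We use the idea of Caffarelli and Valdinoci [CV], with passage to large scales replacing their limit $s\to1$. At a contact point, the nonlocal equation bounds the detachment from a barrier in integral form. This gives a measure estimate that does not degenerate in the local limit. A Calderón–Zygmund iteration uses that estimate on large cubes, and closeness to a classical minimal surface on small cubes. Simons' theorem then supplies the dimension. The use of sliding profile barriers comes from [S1].

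Two ingredients make this work for general kernels: a Liouville lemma that replaces density estimates (Lemma 5), and a barrier estimate that needs only the first moment (Lemma 8).

We freely use the classical theory of perimeter minimizers [G].

## 2. Preliminaries

After a dilation, $K\ge c>0$ on $B_2$. Fix $\delta_0\in(0,\frac12)$ and $c_0>0$ such that $W''(t)\ge c_0$ for $1-\delta_0\le|t|\le1$. The hypotheses are invariant under $u\mapsto-u$, $W(t)\mapsto W(-t)$, so each statement below has a symmetric counterpart.

Fix a smooth $\zeta$ with $0\le\zeta\le1$, $\zeta=0$ on $B_{1/2}$ and $\zeta=1$ outside $B_1$. Put $\zeta_\rho=\zeta(\cdot/\rho)$. By (H1), for $\rho\ge1$,
$$|L(\zeta_\rho v)-\zeta_\rho Lv|\le C\|v\|_{C^2}/\rho.\tag{2}$$

We use two maximum principles.

- If $v\in C^2_b$, there are points $x_k$ with $v(x_k)\to\sup v$ and $\limsup Lv(x_k)\le0$. To see this, add a small bump centred near an almost-maximum.
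- If $v\in C_b^2$ is nonnegative, $|Lv|\le Cv$ and $v(x)=0$, then $v=0$ on $B_2(x)$, hence everywhere.

Choose radial continuous compactly supported kernels $0\le K_1\le K_2\le\dots$ increasing to $K$. We arrange that $K_1$ is smooth, $K_1(0)>0$, and $m:=\int K_1>\max(-W'')$.

**Lemma 2.** *Solutions satisfy $\|D^ku\|_\infty\le C_k$ for every $k$, where $C_k$ depends only on $k,K_1,W$.*

*Proof.* Let $L'$ have kernel $K-K_1$. Suppose $v$ is bounded and $bv-L'v=f$, with $0<c\le b\le\Lambda$. Mollify the equation $(\Lambda-L')v=f+(\Lambda-b)v$ and apply the first maximum principle. This gives $\|v\|_\infty\le\|f\|_\infty/c$.

Equation (1) reads $mu+W'(u)-L'u=K_1*u$, and $m+W''\ge c$. Apply the estimate to difference quotients of $u$, then inductively to those of its derivatives. ∎

Extend $W$ to a smooth nonnegative function on $\mathbb R$. By truncation, a solution is a minimizer exactly when
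$$\mathcal Q(u;\varphi):=\frac14\iint(\delta_z\varphi)^2K+\int\big[W(u+\varphi)-W(u)-W'(u)\varphi\big]\ge0$$
for all compactly supported Lipschitz $\varphi$. Hence both solutions and minimizers form compact families in $C^\infty_{\rm loc}$.

Write $\mathsf e(v)=\frac14\int(\delta_zv)^2K\,dz+W(v)$, so that $\int_\Omega\mathsf e(v)\le E(v,\Omega)\le2\int_\Omega\mathsf e(v)$. For a function $\gamma(x_n)$, put $I(\gamma)=\int_{\mathbb R}\mathsf e(\gamma)\,dx_n$. Let $E_i,I_i$ be the same quantities for the kernel $K_i$. We use the following results of Alberti and Bellettini.

- [AB1] Among functions $\gamma:\mathbb R\to[-1,1]$ with $\gamma(\pm\infty)=\pm1$, the functional $I_i$ attains its minimum $\sigma_i>0$ at a nondecreasing $g_i$.
- [AB2] If $|v_j|\le1$, $R_j\to\infty$ and $R_j^{1-n}E_i(v_j,B_{\rho R_j})$ is bounded, then $v_j(R_j\cdot)$ is precompact in $L^1(B_\rho)$. Along any convergent subsequence the limit has the form $\chi_F-\chi_{F^c}$, and
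$$\sigma_i\operatorname{Per}(F,B_\rho)\le\liminf R_j^{1-n}E_i(v_j,B_{\rho R_j}).$$

**Lemma 3.** *The limit $\sigma=\lim\sigma_i$ is finite. There is a solution $g(x_n)$ with $g'>0$, $g(0)=0$, $g(\pm\infty)=\pm1$ and $I(g)\le\sigma$.*

*Proof.* The $\sigma_i$ are nondecreasing. They are bounded by the energy $I$ of a piecewise linear transition, which is finite by (H1).

Each $g_i$ solves the equation with kernel $K_i$, so Lemma 2 applies uniformly in $i$. Normalize $g_i(0)=0$ and take a subsequential limit $g$. It solves (1), and $I(g)\le\sigma$ by Fatou's lemma. Finiteness of $\int W(g)$ gives the limits. The strong maximum principle gives $g'>0$. ∎

## 3. Minimizers at large scales

Let $\xi_t(x)=\min(1,(|x|-t)_+)$ for $t\ge1$. Comparing a minimizer $u$ with $-1+\xi_t(1+u)$ gives
$$\begin{aligned}E(u,B_{t+1})\le{}&C\int_{B_{t+1}\setminus B_t}\big[\mathsf e(u)+(1+u)^2\big]\\&+C\int K(z)\int_{B_{t+1}}(1+u(x+z))^2(\delta_z\xi_t(x))^2\,dx\,dz.\end{aligned}\tag{3}$$
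Since $\int(\delta_z\xi_t)^2dx\le C\omega(z)t^{n-1}$, it follows that $E(u,B_t)\le Ct^{n-1}$.

**Lemma 4.** *Let $u_j$ be minimizers and $R_j\to\infty$. A subsequence of $u_j(R_j\cdot)$ converges in $L^1_{\rm loc}$ to $\chi_F-\chi_{F^c}$, where $F$ minimizes perimeter in $\mathbb R^n$.*

*Proof.* Apply [AB2] and let $i\to\infty$. This gives convergence, together with
$$\sigma\operatorname{Per}(F,B_\rho)\le\liminf R_j^{1-n}E(u_j,B_{\rho R_j}).$$
Let $G$ have locally finite perimeter, with $G\triangle F\Subset B_\rho$ and $\operatorname{Per}(G,\partial B_\rho)=0$. Fix $\rho'>\rho$.

*Recovery sequence.* Let $\gamma_\varepsilon$ be the truncation of $(1+\varepsilon)g$ to $[-1,1]$. It equals $\pm1$ outside a compact interval. Since $W(\gamma_\varepsilon)\le CW(g)$, we have $\limsup_{\varepsilon\to0}I(\gamma_\varepsilon)\le\sigma$.

For a bounded smooth set $G'$, let $w_R$ be $\gamma_\varepsilon$ composed with the signed distance to $\partial(RG')$, positive inside. Then $R^{1-n}\int(\delta_zw_R)^2dx\le C\omega(z)$. Using normal coordinates for fixed $z$, and then dominated convergence in $z$, we get
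$$\limsup_{R\to\infty}R^{1-n}E(w_R,B_{\rho'R})\le I(\gamma_\varepsilon)\operatorname{Per}(G',\overline B_{\rho'}).$$
Approximate $G$ by smooth sets and diagonalize. We obtain uniformly Lipschitz $w_j$ with $|w_j|\le1$ and $w_j(R_j\cdot)\to\chi_G-\chi_{G^c}$ in $L^1(B_{\rho'+1})$, such that
$$\limsup R_j^{1-n}E(w_j,B_{\rho'R_j})\le\sigma\operatorname{Per}(G,\overline B_{\rho'}).$$

*Gluing.* For $t\in(\rho R_j,\rho'R_j-1)$, compare $u_j$ in $B_{t+1}$ with $w_j+\xi_t(u_j-w_j)$. With $a_j=|u_j-w_j|$, this gives
$$\begin{aligned}E(u_j,B_{\rho R_j})\le{}&E(w_j,B_{\rho'R_j})+C\int_{B_{t+1}\setminus B_t}a_j\\&+C\iint_{N_t}\min\big(|z|^2,a_j(x)+a_j(x+z)\big)K(z)\,dx\,dz.\end{aligned}$$
Here $N_t$ is the set where $\min(|x|,|x+z|)<t+1$ and $\max(|x|,|x+z|)>t$.

For fixed $z$, the section of $N_t$ has measure at most $Ct^{n-1}(1+|z|)$. For fixed $(x,z)$, the set of $t$ with $(x,z)\in N_t$ has length at most $1+|z|$. Also $\int a_j=o(R_j^n)$ over any fixed neighbourhood of $B_{\rho'R_j}\setminus B_{\rho R_j}$.

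Average in $t$ and divide by $R_j^{n-1}$. The first error tends to zero. In the second, the contribution of each $z$ tends to zero and is dominated by $C\omega(z)K(z)$. Thus $\operatorname{Per}(F,B_\rho)\le\operatorname{Per}(G,\overline B_{\rho'})$. Let $\rho'\downarrow\rho$. ∎

**Lemma 5.** *Let $u$ be a minimizer. If, for some $R_0$, every closed ball of radius $R_0$ meets $\{u\le0\}$, then $u\equiv-1$.*

*Proof.* Constants here may depend on $R_0$. For every $y$,
$$\int_{B_{R_0}(y)}(1+u)^2\le C\int_{B_{R_0+1}(y)}W(u).\tag{4}$$
If $u\le0$ on $B_{R_0}(y)$, this follows from (H2). Otherwise the closed ball contains a zero of $u$, and Lemma 2 bounds the right side from below.

Let $M(R)=\sup_y\int_{B_R(y)}\mathsf e(u)$, which is finite. Average (3) over $t\in(R,2R)$, using $\int(\delta_z\xi_t)^2dt\le\omega(z)$. For large $R$, (4) and a covering give
$$M(R)\le\frac CR\sup_y\int_{B_{3R}(y)}\big[\mathsf e(u)+(1+u)^2\big]\le\frac CR M(R).$$
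Hence $\mathsf e(u)\equiv0$, and so $u\equiv-1$. ∎

In particular, a nonconstant minimizer has a nonempty zero set $\Sigma=\{u=0\}$.

**Lemma 6.** *(i) In Lemma 4 the convergence is locally uniform off $\partial F$. The rescaled zero sets converge locally to $\partial F$ in the Hausdorff sense.*

*(ii) There is $C_2$ such that $1-|u(x)|\le C_2/\operatorname{dist}(x,\Sigma)$ for all nonconstant minimizers, and $1-|g(t)|\le C_2/|t|$.*

*Proof.* (i) By the density estimates, there is $\delta_1\in(0,1)$ such that a perimeter minimizer with $2|F\cap B_1|\le\delta_1|B_1|$ has $|F\cap B_{1/2}|=0$. By Lemma 4 and contradiction, there is $R_0$ with the following property for all minimizers and all $R\ge R_0$: if the mean of $1+u$ on $B_R(x)$ is at most $\delta_1$, then so is its mean on $B_{R/2}(x)$. Iterating, the same hypothesis gives a point of $B_{R_0}(x)$ where $u<0$.

Let $X_j\to X\notin\overline F$. For each fixed $x$ and large $j$, the hypothesis holds for $u_j$ on $B_{cR_j}(R_jX_j+x)$, with $c>0$ small. So every limit of $u_j(R_jX_j+\cdot)$ is $-1$, by Lemma 5. The interior of $F$ is symmetric. Convergence of the zero sets follows from the intermediate value theorem.

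(ii) By Lemma 5 and compactness, there is $\rho_0\ge1$ such that $|u|\ge1-\delta_0$ at distance at least $\rho_0$ from $\Sigma$. Suppose $u(0)>0$ and $R=\operatorname{dist}(0,\Sigma)\ge2\rho_0$.

The function $v=1-u-2\zeta_{R/2}$ is nonpositive outside $B_{R/2}$. If $v(0)>0$, then at a maximum point of $v$ we have
$$0\ge Lv\ge c_0(1-u)-C/R\ge c_0v(0)-C/R.$$
Since $v(0)=1-u(0)$, the bound follows. The same argument applies to $g$. ∎

Call a nonconstant minimizer *uniformly flat* if, for all $x_j\in\Sigma$ and $R_j\to\infty$, every limit set $F$ of $u(x_j+R_j\cdot)$ is a half-space. By Lemma 6, such a limit always has $0\in\partial F$. For $x\in\Sigma$, define the width
$$\operatorname{wd}(x,R)=\min_{|\nu|=1}\ \sup_{y\in\Sigma\cap B_R(x)}|(y-x)\cdot\nu|.$$

**Lemma 7.** *A nonconstant minimizer is uniformly flat if $n\le7$, or if $n=8$ and $\partial_nu\ge0$, or under the hypothesis of Theorem 1(c).*

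*Proof.* The first case is Simons' theorem.

The second case is also classical. A tangent cone of $F$ at infinity is monotone in $x_8$ and smooth off its vertex. On its link, which is connected, the normal component $N_8$ has a sign and solves $\Delta N_8+|\mathrm{II}|^2N_8=0$. So $N_8$ is constant. If it is nonzero, then $\mathrm{II}=0$. If it is zero, the cone is a cylinder and is therefore smooth at its vertex. In both cases the cone is a half-space, and so is $F$, by the monotonicity formula.

For the third case, De Giorgi's regularity theorem gives $\varepsilon,\eta\in(0,\frac12)$ with the following property. If a minimizing boundary through $0$ lies within $\varepsilon$ of a hyperplane in $B_1$, then in $B_{2\eta}$ it has universally bounded curvature and lies within $\eta\varepsilon/2$ of its tangent plane at $0$. By Lemmas 4 and 6, there is $R_0$ such that, for $x\in\Sigma$ and $R\ge R_0$,
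$$\operatorname{wd}(x,R)\le\varepsilon R\quad\Longrightarrow\quad\operatorname{wd}(x,\eta R)\le\varepsilon\eta R.$$
Given such $x,R$, choose $k_j$ with $\eta^{-k_j}R\in[\eta R_j,R_j]$. The width at that scale is $o(R_j)$, so iteration gives $\operatorname{wd}(x,R)\le\varepsilon R$. Thus every limit $F$ is $\varepsilon$-flat at all scales, and is a half-space. ∎

## 4. Barriers and contact points

A bounded smooth open set $D$ is *$\kappa$-regular* if it has interior and exterior tangent balls of radius $1/\kappa$ at every boundary point. Let $d$ be its signed distance, positive inside. On $\{|d|\le1/(2\kappa)\}$, the function $d$ is smooth and $|D^2d|\le2\kappa$. Throughout, $\kappa\le\kappa_0$, a small constant depending on $n,K,W$.

**Lemma 8.** *Let $|d(x)|\le1/(4\kappa)$ and $\nu=\nabla d(x)$. The mean of*
$$|g(d(x+z))-g(d(x)+\nu\cdot z)|$$
*over $\{|z|=\rho\}$ is at most $C\kappa\min(\rho,\rho^2)$. Consequently*
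$$|L(g\circ d)(x)-W'(g(d(x)))|\le C_1\kappa.\tag{5}$$

*Proof.* The first assertion is trivial for $\rho\ge1/(4\kappa)$. Otherwise put $\varepsilon=\kappa\rho<\frac14$, and let $\alpha$ be the angle between $z$ and $\nu$. Along the normal line, $d$ is affine and $\nabla d=\nu$. Taylor expansion at $x+(\nu\cdot z)\nu$ gives
$$|d(x+z)-d(x)-\rho\cos\alpha|\le\kappa\rho^2\sin^2\alpha.$$
This proves the bound $C\kappa\rho^2$.

For the bound $C\kappa\rho$, write $|g(a)-g(b)|$ as the integral of $g'(\tau)$ over the $\tau$ between $a$ and $b$. Since $\int g'=2$, it suffices to show that, for each real $\tau'$, the set
$$\{\alpha\in(0,\pi):|\cos\alpha-\tau'|\le\varepsilon\sin^2\alpha\}$$
has length at most $C\varepsilon$. It is empty unless $\tau'=\cos\beta$ for some $\beta\in[0,\pi]$. By concavity of the sine,
$$|\cos\alpha-\cos\beta|=2\sin\tfrac{\alpha+\beta}2\,\big|\sin\tfrac{\alpha-\beta}2\big|\ge\tfrac1\pi|\alpha-\beta|\sin\alpha.$$
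So $|\alpha-\beta|\le\pi\varepsilon$ on this set.

Finally, $z\mapsto g(d(x)+\nu\cdot z)$ solves (1). Integrating against the radial kernel gives (5). ∎

Fix $C_0>\max(8C_2,C_1/c_0)$ and put
$$\phi_D=g\circ d-C_0\kappa.$$
Choose $T_0$ such that $|g(t)|>1-\delta_0/2$ for $|t|\ge T_0$, and let $T=T_0+2C_2/\delta_0$. We require $C_0\kappa_0<\min(\delta_0/2,g(1))$.

Say that $D$ *touches $u$ at $x$* if $\phi_D\le u$ in $\mathbb R^n$, with equality at $x$.

**Lemma 9.** *Let $u$ be a nonconstant minimizer.*

*(i) If $u>0$ on $\{d>-T\}$, then $\phi_D<u$.*

*(ii) If $D$ touches $u$ at $x$, then $|d(x)|\le T$, $\operatorname{dist}(x,\Sigma)\le T$, and*
$$\int_{B_2(x)}(u-\phi_D)\le C\kappa.\tag{6}$$

*Proof.* In both cases $u>0$ on $\{d\ge1\}$. By Lemma 6(ii) and $C_0>8C_2$, we have $\phi_D<u$ wherever $|d|\ge1/(4\kappa)$.

Suppose $\phi_D-u$ has a nonnegative maximum at $x$. By (5),
$$W'(g(d(x)))-W'(u(x))\le C_1\kappa,\qquad g(d(x))-u(x)\ge C_0\kappa.$$
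Since $c_0C_0>C_1$, the two values cannot both lie in $[1-\delta_0,1]$, nor both in $[-1,-1+\delta_0]$. Hence
$$u(x)<1-\delta_0,\qquad g(d(x))>-1+\delta_0.$$

In case (i), this gives $d(x)>-T_0$, so $u>0$ on $B_{T-T_0}(x)$. Lemma 6(ii) then gives $u(x)\ge1-\delta_0/2$, a contradiction.

In case (ii), both $|u(x)|$ and $|g(d(x))|$ are less than $1-\delta_0/2$. This gives the two distance bounds. Moreover,
$$\int(u-\phi_D)(x+z)K(z)\,dz=L(u-\phi_D)(x)\le C\kappa.$$
The integrand is nonnegative and $K\ge c$ on $B_2$, which proves (6). ∎

By continuity we obtain the following **sliding principle**. Suppose $u>0$ on the $T$-neighbourhood of $D+s_0e_n$, and $D+s_1e_n$ contains a unit ball centred on $\Sigma$. Then $D+se_n$ touches $u$ for some $s$ between $s_0$ and $s_1$.

**Lemma 10.** *If two balls of radius $1/\kappa$ touch $u$ at points $x,\tilde x$ with $|x-\tilde x|\le1$, then their centres are at distance at most $C=C(n,K,W)$.*

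*Proof.* By (6), $\int_{B_1(x)}|g\circ d-g\circ\tilde d|\le C\kappa$. On this ball $|d|,|\tilde d|\le T+2$, so $\int_{B_1(x)}|d-\tilde d|\le C\kappa$. Since $|D^2(d-\tilde d)|\le4\kappa$ there, both $d-\tilde d$ and its gradient are $O(\kappa)$ at $x$. The first centre is $x+(\kappa^{-1}-d(x))\nabla d(x)$, and the second is given by the same formula with $\tilde d$. ∎

**Lemma 11.** *Let $\kappa_j\to0$, and let $\kappa_j$-regular sets $D_j$ touch nonconstant minimizers $u_j$ at $0$. If $\kappa_j^{-1}D^2d_j$ converges locally uniformly to a constant matrix $\mathcal M$, then $\operatorname{tr}\mathcal M\le0$.*

*Proof.* Along a subsequence, $d_j\to\ell(x)=t_0+\nu\cdot x$ locally in $C^2$. Since $D^2d_j\nabla d_j=0$, we have $\mathcal M\nu=0$.

Let $q_j=\kappa_j^{-1}[L(g\circ d_j)-W'(g\circ d_j)]$. Use Taylor expansion on each sphere, and dominated convergence in the radius by Lemma 8. Locally uniformly,
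$$q_j(x)\to q(x)=\frac{\operatorname{tr}\mathcal M}{2(n-1)}\int g'(\ell(x+z))\big(|z|^2-(\nu\cdot z)^2\big)K(z)\,dz.$$
Suppose $\operatorname{tr}\mathcal M>0$. Then $q\ge0$ everywhere, and $q\ge q_0>0$ on the slab $S=\{|\ell|\le T\}$.

Put $\psi=g'\circ\ell$ and $V=W''(g\circ\ell)$. Then $L\psi=V\psi$, and $V\ge c_0$ off $S$. The functions $w_j=(u_j-g\circ d_j)/\kappa_j$ satisfy $w_j\ge-C_0=w_j(0)$.

Fix $\Lambda>C_0$ with $\Lambda\psi>C_0$ on $S$. For $0<\delta<C_0$ and $\rho\ge1$, define
$$v_j=w_j+\delta+\Lambda\zeta_\rho\psi+\Lambda\zeta_{2\rho}+\lambda_j\psi,$$
where $\lambda_j$ is the least number making $v_j\ge0$ on $\overline B_{2\rho}$. Evaluation at $0$ shows $\lambda_j>0$. Hence $v_j>0$ outside $B_{2\rho}$ and on $S\setminus B_\rho$.

So $v_j$ attains the global minimum $0$ at some $y_j\in B_{2\rho}$. There $-C_0\le w_j\le0$, and therefore $Lw_j=Vw_j-q+o(1)$. By (2), at $y_j$ we have
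$$0\le Lv_j\le-V(\delta+\Lambda\zeta_{2\rho})-q+C/\rho+o(1),$$
with $C$ independent of $\delta$ and $\rho$.

If $y_j\notin S$, the right side is at most $-c_0\delta+C/\rho+o(1)$. If $y_j\in S$, then $y_j\in B_\rho$, where $\zeta_{2\rho}=0$, and the right side is at most $C\delta-q_0+C/\rho+o(1)$. Choosing $\delta$ small and then $\rho$ large gives a contradiction. ∎

## 5. The harmonic limit

Fix a uniformly flat minimizer $u$. Let $u_j$ be obtained from $u$ by rigid motions. Let $\theta=\theta_j$ and $r=r_j$ satisfy $\theta\to\infty$ and $\theta/r\to0$. Define
$$U_j(A)=\{x:x_n<-A\theta(1+|x|^2/r^2)\}.$$
The sequence is *trapped* if, for some $A>0$, we have $u_j>0$ on $U_j(A)$ and $u_j<0$ on $-U_j(A)$. It *has floor zero* if, in addition, for every $\varepsilon>0$ we have $u_j>0$ on $U_j(\varepsilon)$ for large $j$.

Both properties survive horizontal translations of size $O(r)$. They also survive replacing $r$ by any $l\le r$ with $\theta/l\to0$. Trapping survives vertical translations of size $O(\theta)$ as well.

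For a trapped sequence, let $\Sigma_j=\{u_j=0\}\cap\{|x_n|\le r\}$. For $|x'|=O(r)$ and large $j$, we have $u_j(x',-r)>0>u_j(x',r)$. So the vertical line over $x'$ meets $\Sigma_j$, and only at heights $O(\theta)$. Denote the lowest and highest of these heights by $\theta f_j^-(x')$ and $\theta f_j^+(x')$. These functions are semicontinuous, hence measurable.

Along a subsequence, the sets $\{(x'/r,x_n/\theta):x\in\Sigma_j\}$ converge in the Kuratowski sense to a closed set $\Gamma$. Its vertical sections are nonempty and locally bounded. Their minimum $f^-$ is lower semicontinuous on $\mathbb R^{n-1}$, and their maximum $f^+$ is upper semicontinuous. Trapping and the intermediate value theorem give
$$|x_j|=O(r),\quad u_j(x_j)\le0,\quad x_j'/r\to X\quad\Longrightarrow\quad\liminf x_{j,n}/\theta\ge f^-(X).\tag{7}$$

**Lemma 12.** *The function $f^-$ is superharmonic and $f^+$ is subharmonic.*

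*Proof.* It suffices to show that $f^-$ is a viscosity supersolution. Let a smooth $P$ touch $f^-$ strictly from below at $X_0$. Since $f^-\ge-A(1+|X|^2)$, we may modify $P$ away from $X_0$ so that $P<f^-$ off $X_0$, and $P=-2A(1+|X|^2)$ outside a compact set. Put
$$G_j(x)=\theta P(x'/r)-2A\theta x_n^2/r^2-x_n,\qquad D_j(s)=\{G_j>0\}+s\theta e_n.$$
We have $|D^2G_j|\le C\theta/r^2$. On $\{G_j=0\}$,
$$|\nabla G_j|^2=1+(\theta/r)^2(|\nabla P|^2+8AP).$$
This tends to $1$ uniformly, because $|\nabla P|^2+8AP$ is bounded. By Taylor's formula, the bounded sets $D_j(s)$ are $\kappa_j$-regular with $\kappa_j=C\theta/r^2$.

Suppose $s_j\to s$, the points $z_j$ stay within bounded distance of $D_j(s_j)$, and $u_j(z_j)\le0$. Then
$$-A(1+|z_j|^2/r^2)\le z_{j,n}/\theta\le C-\tfrac32A|z_j|^2/r^2.$$
So $|z_j|=O(r)$ and $z_{j,n}=O(\theta)$. By (7), each limit $X$ of $z_j'/r$ satisfies
$$f^-(X)\le P(X)+s.\tag{8}$$

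Fix $s>0$. By (8) applied with $-s$, we have $u_j>0$ on the $T$-neighbourhood of $D_j(-s)$ for large $j$. Since $(X_0,P(X_0))\in\Gamma$, the set $D_j(s)$ contains a unit ball centred on $\Sigma_j$ for large $j$. The sliding principle and a diagonal choice give $s_j\to0$ such that $D_j(s_j)$ touches $u_j$ at some $x_j$.

By Lemma 9 and (8), $x_j'/r\to X_0$ and $x_{j,n}=O(\theta)$. Within bounded distance of $x_j$, the inner normal of $D_j(s_j)$ therefore tends to $-e_n$. The second fundamental form, multiplied by $r^2/\theta$, tends to $D^2P(X_0)$. Thus
$$(r^2/\theta)D^2d_j(x_j+\cdot)\to\operatorname{diag}(D^2P(X_0),0)$$
locally uniformly. Lemma 11 gives $\Delta P(X_0)\le0$. ∎

**Lemma 13.** *If $x_j,y_j\in\Sigma_j$, $|x_j'|=O(r)$ and $|x_j'-y_j'|=O(\theta)$, then $x_{j,n}-y_{j,n}=o(\theta)$.*

*Proof.* By uniform flatness, the zero sets of $u_j(x_j+\theta\,\cdot)$ subconverge to a hyperplane through $0$. By trapping, this hyperplane lies in a horizontal slab, so it is horizontal. The points $(y_j-x_j)/\theta$ are bounded, and their limits lie on it. ∎

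The next lemma has the two-regime structure of [CV].

**Lemma 14.** *There are $M>1$ and $\mu\in(0,1)$, depending only on $n,K,W$, with the following property. Suppose the sequence has floor zero, and let $Q^j\subset\mathbb R^{n-1}$ be the cube of side $r$ centred at $0$. For each $t>0$ and all sufficiently large $j$, every cube $Q\subset Q^j$ satisfies*
$$\inf_{3Q}f_j^-\le t\quad\Longrightarrow\quad|\{f_j^-\le Mt\}\cap Q|\ge\mu|Q|.$$

*Proof.* It suffices to prove the conclusion along a subsequence of any sequence of cubes $Q_j$ satisfying the hypothesis. Let $l=l_j$ be their sides.

*Small cubes.* If $l=O(\theta)$, Lemma 13 gives $f_j^-\le t+o(1)$ on $Q_j$, and any $M\ge2$ works.

*Large cubes.* Suppose $l/\theta\to\infty$. Centre $Q_j$ at $0$ and replace $r$ by $l$. The new limit $f^-$ is nonnegative and superharmonic. It is at most $t$ somewhere in the closed cube of side $3$. By the mean value inequality, $f^-<C_3t$ somewhere in $\{|X|<1/16\}$, where $C_3=C_3(n)\ge1$.

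Put $H=C_3t\theta$. For large $j$, there is $z\in\Sigma_j$ with $|z'|\le l/16$ and $z_n\le H$.

Let $\kappa=128H/l^2$, so that $\kappa l\to0$. For $|y'|\le l/16$ and $s\in[-H,3H]$, consider the ball of radius $1/\kappa$ with top point $p=(y',s)$. Its signed distance satisfies
$$d(x)-\tfrac\kappa2d(x)^2=s-x_n-64H|x-p|^2/l^2.\tag{9}$$
Suppose $d(x)\ge-2T$ and $u_j(x)\le0$. By (9) and the floor condition, uniformly in $y'$ and $s$,
$$x_n\le s+3T,\qquad(64-o(1))|x-p|^2/l^2\le s/H+o(1).\tag{10}$$
This is impossible for $s=-H$. For $s=3H$, (9) gives $d(z)\ge(1-o(1))H\ge1$.

By the sliding principle, for each $y'$ one of these balls touches $u_j$, at a point $x(y')$. By Lemma 9 and (10), there is a zero $\hat x$ within distance $T$ of $x(y')$, with $|\hat x-p|\le l/4$ and $\hat x_n\le4H$.

Tile $\mathbb R^{n-1}$ by cubes of diameter $1$. Call a tile *marked* if it contains the projection of some $x(y')$. For large $j$, marked tiles lie in $Q_j$, and $f_j^-\le5C_3t$ on them by Lemma 13. It remains to count them.

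Let $x,\tilde x$ be contact points over the same tile, with $\tilde x_n\le x_n$, and let $d,\tilde d$ belong to their balls. Both barriers lie below $u_j$, so $d(\tilde x)\le\tilde d(\tilde x)\le T$. Since $\kappa l\to0$, we have $\partial_nd\le-\frac12$ in $B_l$. Therefore
$$T\ge d(\tilde x)\ge-T-1+\tfrac12(x_n-\tilde x_n).$$
So the contact points over one tile are covered by boundedly many sets of diameter $1$. By Lemma 10, the corresponding $y'$ form a set of outer measure at most $C(n,K,W)$. Hence there are at least $c\,l^{n-1}$ marked tiles. Take $M=5C_3$. ∎

**Proposition 15.** *For every trapped sequence, $f^-=f^+$. Thus $\Gamma$ is the graph of an entire harmonic function.*

*Proof.* After a translation, it suffices to assume $f^-(0)=0$ and show that $b:=f^+(0)$ vanishes. Take points $p_j,q_j\in\Sigma_j$ whose rescalings converge to $(0,0)$ and $(0,b)$. Choose $l=o(r)$ so large that $\theta+|p_j'|+|q_j'|=o(l)$.

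With $l$ in place of $r$, the sequence has floor zero. Indeed, given $\varepsilon>0$, choose $\eta$ such that $f^->-\varepsilon/2$ on $\{|X|\le\eta\}$. Let $x_n<-\varepsilon\theta(1+|x|^2/l^2)$, with $j$ large. If $|x|\ge\eta r$, then $x$ lies in the original set $U_j(A)$. If $|x|\le\eta r$, then $u_j(x)>0$ by (7).

Let $Q^j$ have side $l$. Fix $t>0$ and put $Z_k=\{f_j^->M^kt\}\cap Q^j$. For any fixed range of $k$ and large $j$, Lemma 14 gives two facts.

- $|Z_1|\le(1-\mu)|Q^j|$, because $f_j^-(p_j')\le t$.
- If a proper dyadic subcube $Q$ has $|Z_{k+1}\cap Q|>(1-\mu)|Q|$, then its parent, which lies in $3Q$, is contained in $Z_k$.

These are the hypotheses of the Calderón–Zygmund lemma [CC, Lemma 4.2], which yields $|Z_{k+1}|\le(1-\mu)|Z_k|$. Thus $|Z_k|\le(1-\mu)^k|Q^j|$.

Given $\tau>0$, take $t=\tau M^{-k}$ with $k$ arbitrary. It follows that $f_j^-\le\tau$ on all but a vanishing fraction of $Q^j$. Symmetrically, using $q_j$, we have $f_j^+\ge b-\tau$ on all but a vanishing fraction. But $f_j^+-f_j^-\to0$ uniformly on $Q^j$, by Lemma 13. Hence $b\le2\tau$ for every $\tau>0$. ∎

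## 6. Rigidity

**Proposition 16.** *Every uniformly flat minimizer is one-dimensional.*

Together with Lemma 7, this proves Theorem 1(a) and (c).

*Proof. Step 1: the zero set lies in a slab.* The function $h(R)=\sup_{x\in\Sigma}\operatorname{wd}(x,R)$ is nondecreasing, and $h(R)=o(R)$. Suppose it is unbounded. Choose $r=r_j\ge j$ with
$$h(r)/r\ge\tfrac12\sup_{R\ge j}h(R)/R,$$
and put $\theta=h(r)$. Then $\theta\to\infty$ and $\theta/r\to0$. Translate so that $0\in\Sigma$ and $\operatorname{wd}(0,r)\ge\theta/2$.

For each $k\ge0$, there is a unit vector $\nu_k$ with
$$\Sigma\cap B_{2^kr}\subset\{|x\cdot\nu_k|\le2^{k+1}\theta\}.$$
For large $j$ and all $k$, uniform flatness forces $u$ to have opposite signs on the two parts of the ball outside this slab. Orient $\nu_k$ towards the negative part.

Then $|\nu_{k+1}-\nu_k|\le16\theta/r$. Otherwise $u$ would have both signs at the point $2^{k-1}r(\nu_{k+1}-\nu_k)/|\nu_{k+1}-\nu_k|$.

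Rotate so that $\nu_0=e_n$, and call the resulting function $u_j$. In $B_{2^kr}$ it has the sign of $-x_n$ wherever $|x_n|>(2+16k)2^k\theta$. Hence it has that sign wherever
$$|x_n|>A\theta(1+|x|^2/r^2)^{3/4},$$
for an absolute constant $A$.

The sequence is therefore trapped. By Proposition 15, $\Gamma$ is the graph of a harmonic function that vanishes at $0$ and grows at most like $|X|^{3/2}$. Such a function is linear. This gives $\operatorname{wd}(0,r)=o(\theta)$, a contradiction.

So $h$ is bounded and $\Sigma$ lies in a slab. By uniform flatness, $u$ has opposite signs on its two sides. After a rotation, Lemma 6(ii) shows that $u\to\pm1$ uniformly as $x_n\to\pm\infty$.

*Step 2: sliding, as in [BHM].* Choose $b$ such that $\pm u\ge1-\delta_0$ on $\{\pm x_n\ge b\}$. Fix $p=(p',1)$ and put $u^\tau=u(\cdot+\tau p)$.

Suppose that, wherever $u>u^\tau$, both values lie within $\delta_0$ of the same well. Then $L(u-u^\tau)\ge c_0(u-u^\tau)$ at those points, and the maximum principle gives $u^\tau\ge u$. This criterion applies for all $\tau>2b$.

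Let $\tau_*\ge0$ be least such that $u^\tau\ge u$ for all $\tau\ge\tau_*$, and suppose $\tau_*>0$. Then $u^{\tau_*}-u$ has a positive infimum on $S=\{-b-\tau_*\le x_n\le b\}$. Otherwise, by the strong maximum principle, a limit of horizontal translates of $u$ would have period $\tau_*p$, contradicting the uniform limits.

Thus $u^\tau\ge u$ on $S$ for $\tau$ slightly below $\tau_*$. Off $S$, the two functions lie near the same well. The criterion applies again, contradicting the definition of $\tau_*$.

Hence $\partial_pu\ge0$ for every $p'\in\mathbb R^{n-1}$, and $u$ depends only on $x_n$. ∎

## 7. Monotone solutions

The following is a version of the calibration argument of [AAC, CEF].

**Lemma 17.** *Let $u$ be a solution with $\partial_nu\ge0$. If its limits $u^\pm$ as $x_n\to\pm\infty$ are minimizers in $\mathbb R^n$, then so is $u$.*

*Proof.* We have $\mathcal Q(u;\varphi)\ge\mathcal Q(u;\varphi_+)+\mathcal Q(u;-\varphi_-)$. By symmetry, it suffices to treat $\varphi\ge0$. For $t\ge0$, put
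$$u^t=u(\cdot+te_n),\qquad\psi_t=\partial_nu^t,\qquad\varphi_t=(u+\varphi-u^t)_+.$$
The $\varphi_t$ are uniformly Lipschitz and supported in $\operatorname{supp}\varphi$. Almost everywhere, $\partial_t\varphi_t=-\psi_t\chi_{\{\varphi_t>0\}}$.

Let $\mathcal Q_\varepsilon$ and $L_\varepsilon$ use the integrable kernel $K_\varepsilon=K\chi_{\{|z|>\varepsilon\}}$. Since $L\psi_t=W''(u^t)\psi_t$, for almost every $t$,
$$\frac d{dt}\mathcal Q_\varepsilon(u^t;\varphi_t)=-\iint\varphi_t(x)\,(\psi_t\chi_{\{\varphi_t=0\}})(x+z)\,K_\varepsilon(z)\,dx\,dz+\int\varphi_t(L_\varepsilon-L)\psi_t.$$
The first term is nonpositive. The second tends to zero as $\varepsilon\to0$, uniformly in $t$. So $\mathcal Q(u^t;\varphi_t)$ is nonincreasing. Letting $t\to\infty$ gives
$$\mathcal Q(u;\varphi)\ge\mathcal Q\big(u^+;(u+\varphi-u^+)_+\big)\ge0.\qquad∎$$

**Proof of Theorem 1(b).** The constants $\pm1$ are minimizers. Apply Lemma 17, Lemma 7 and Proposition 16. ∎

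**Proof of Theorem 1(d).** Call a solution $v$ *stable* if
$$\mathcal S(\eta):=\frac12\iint(\delta_z\eta)^2K+\int W''(v)\eta^2\ge0$$
for all compactly supported Lipschitz $\eta$. If $w$ is a directional derivative of $v$, the linearized equation gives
$$\mathcal S(w\eta)=\frac12\iint w(x)w(x+z)(\delta_z\eta(x))^2K(z)\,dx\,dz.\tag{11}$$
Taking $w=\partial_nu>0$ shows that $u$ is stable. So are its limits $u^\pm$.

*Stable solutions in the plane.* Let $v$ be stable in $\mathbb R^2$. We claim that $\mathcal S(w\eta)\le C\|\nabla\eta\|_2^2$. This is immediate from (11) if $K$ has finite second moment.

If $K$ is nonincreasing, write it almost everywhere as a kernel supported in $\overline B_1$ plus $\int_{[1,\infty)}\chi_{B_\rho}\,d\lambda(\rho)$. By (H1), $\int\rho^3d\lambda<\infty$. For the kernel $\chi_{B_\rho}$, integrate by parts in $z$ in (11), moving the derivative off $v(x+z)$. Since $\|\delta_z\eta\|_2\le|z|\|\nabla\eta\|_2$, the boundary and interior terms are both at most $C\rho^3\|\nabla\eta\|_2^2$. This proves the claim.

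For $\eta\ge0$, stability gives
$$0\le\mathcal S(|w|\eta)=\mathcal S(w\eta)-4\iint(w_+\eta)(x)\,(w_-\eta)(x+z)\,K(z)\,dx\,dz.$$
Logarithmic cutoffs now yield $\iint w_+(x)w_-(x+z)K(z)\,dx\,dz=0$.

If $x\in\partial\{w>0\}$, lower semicontinuity of $K$ forces $w_-(x+z)=0$ wherever $K(z)>0$. Then $Lw(x)>0=W''(v)w(x)$, which is impossible. The same holds for $-w$. So every directional derivative is positive, negative or identically zero. Choosing a direction orthogonal to $\nabla v(0)$ shows that $v$ is one-dimensional and monotone. This settles $n=2$.

*Dimension three.* The limits $u^\pm$ solve the planar equation with kernel $\bar K(z')=\int K(z',t)\,dt$, which inherits the hypotheses. They are stable in the plane: test with $\eta(x')\chi(x_3/R)$, divide by $R$, and let $R\to\infty$. Hence they are one-dimensional and monotone.

Their own limits are stable constants. The middle zero of $W'$ is unstable, as a wide bump function shows, so these constants lie in $\{-1,1\}$. By Lemma 17, $u^\pm$ are minimizers in $\mathbb R^3$. By Lemma 17 again, so is $u$, and (a) applies. ∎

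## 8. Optimality, and the water-wave operators

**Proof of Theorem 1(e).** Let $K$ be the fundamental solution of $1-\Delta$. It is a probability density satisfying (H1). Put $V(v)=(1-v^2)^2/16$. The map
$$v\mapsto u=v-V'(v)=(5v-v^3)/4$$
is an increasing diffeomorphism of $[-1,1]$. Define
$$W(u)=V(v)-\tfrac12V'(v)^2=\tfrac1{32}(1-v^2)^2(2-v^2).$$
Then $W'(u)=V'(v)=v-u$, $W''+1=dv/du>0$, and $W''(\pm1)=1$. So (H2) and (H3) hold.

If $|v|\le1$ and $\Delta v=V'(v)$, then $u=(1-\Delta)v$. Hence $v=K*u$ and $Lu=v-u=W'(u)$. Up to a dilation, $\Delta v=V'(v)$ is the classical Allen–Cahn equation. For $n\ge9$, [DKW] provides a monotone solution with limits $\pm1$ that is not one-dimensional. So (b) fails.

For $n\ge8$, [LWW] provides an Allen–Cahn minimizer $v$ that is not one-dimensional. Let $\varphi$ be compactly supported with $|u+\varphi|\le1$. Put $\psi=K*\varphi\in H^1$, so that $|v+\psi|\le1$. We have
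$$\frac14\iint(\delta_z\varphi)^2K=\frac12\int\big[|\nabla\psi|^2+(\varphi-\psi)^2\big].$$
By convexity, $V(b)=\min_{|a|\le1}[W(a)+\frac12(a-b)^2]$ for $|b|\le1$, and the minimum for $b=v$ is attained at $a=u$. Therefore
$$\mathcal Q(u;\varphi)\ge\int\Big[\tfrac12|\nabla\psi|^2+V(v+\psi)-V(v)-V'(v)\psi\Big]\ge0.$$
The last inequality follows from the minimality of $v$ by cutting off $\psi$. So (a) fails. ∎

**Water waves.** For $a\in(-1,1)$, the operator $\mathcal L_a$ of [DMV] is the Fourier multiplier with symbol $-\lim_{y\to0}y^av'(y)$, where
$$(y^av')'=|\xi|^2y^av\ \text{ on }(0,1),\qquad v(0)=1,\qquad v'(1)=0.$$
Let $(\mu_k,\phi_k)$ be the eigenpairs of $-(y^a\phi')'=\mu y^a\phi$ with $\phi(0)=\phi'(1)=0$, orthonormal in $L^2(y^a\,dy)$. Put $b_k=\int_0^1y^a\phi_k$. Expanding $v-1$ in this basis shows that the symbol is
$$|\xi|^2\int_0^1y^av\,dy=\sum_kb_k^2\mu_k\frac{|\xi|^2}{\mu_k+|\xi|^2}.$$
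So $-\mathcal L_a$ has kernel $K=\sum_kb_k^2\mu_kY_k$, where $Y_k$ is the radially decreasing probability density with Fourier transform $\mu_k/(\mu_k+|\xi|^2)$.

The second moment of $K$ is $2n\sum b_k^2<\infty$. Its mass $\sum b_k^2\mu_k$ is infinite, because the constant $1$ violates the Dirichlet condition and so is not in the form domain. Hence Theorem 1 applies to $\mathcal L_au=u-u^3$ for every $a\in(-1,1)$. This proves the conjecture of [DMV, §3.3] for $n\le8$ under the limit assumption.
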